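# Quantitative stability of the random Euclidean traveling salesman tour

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take the shortest tour through $n$ uniform points in $[0,1]^d$, and recompute it $n$ times, each time with a different point resampled. How many essentially different answers appear? Chatterjee and Ray showed that, once a small fraction is discarded, the answers fit into a bounded number of small Hamming balls. We strengthen this in two ways. In every dimension we bound all moments of the number of balls explicitly, and show that $\exp(O((\log n)^{1/d}))$ balls suffice with nothing discarded. In high dimensions a single ball, of radius $d^{-1/4+o(1)}$, contains every answer, even if an adversary moves a positive fraction of the points. The proof also gives the $1/d$ correction to the Beardwood–Halton–Hammersley constant conjectured by Cerf, Boutet de Monvel, Bohigas, Martin and Percus.

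## 1 Introduction

### 1.1 Motivation

Let $X_1,\dots,X_n$ be independent uniform points of $[0,1]^d$, with $d\ge2$. A *tour* is the edge set $G$ of a Hamiltonian cycle on $[n]=\{1,\dots,n\}$. The length of a tour and the distance between two tours are
$$\psi(G)=\sum_{uv\in G}\|X_u-X_v\|,\qquad d_n(G,G')=\frac{|G\,\Delta\, G'|}{n}.$$
Write $\widehat G$ for the shortest tour. Write $\widehat G_i$ for the shortest tour after $X_i$ is replaced by a uniform point $X_i'$ independent of $(X_1,\dots,X_n)$. Let $K_n(\varepsilon,\eta)$ be the least number of $d_n$-balls of radius $\varepsilon$ whose union contains $\widehat G_i$ for at least $(1-\eta)n$ indices $i$.

Chatterjee and Ray [9, Theorem 1.1.1] proved that the sequence $K_n(\varepsilon,\varepsilon)$ is tight for each fixed $\varepsilon$. Their theorem gives no explicit number of balls and no information about the discarded tours. It also does not say that the new tours are close to $\widehat G$. Our first result deals with the first two points in every dimension.

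**Theorem 1.1.1.** *For each $d\ge2$ there is $C=C(d)$ such that, for all $n\ge3$, $p\ge1$ and $\varepsilon,\eta\in(0,1/2]$,*
$$\mathbb E\,K_n(\varepsilon,\eta)^p\le\exp\Big(\varepsilon^{-Cp}\big(\log(1/\eta)\big)^{1/d}\Big).$$

With $\eta=\varepsilon$, this gives the theorem of [9] with $\delta^{-1}\exp(\varepsilon^{-C'})$ balls and failure probability $\delta$. With $\eta=1/(2n)$, it shows that *all* $n$ tours are covered by $\exp(O((\log n)^{1/d}))=n^{o(1)}$ balls.

Our second result deals with the third point. When the dimension is large in terms of $\varepsilon$, one ball is enough, nothing is discarded, and the perturbation may be far larger.

**Theorem 1.1.2.** *There are absolute constants $C$ and $d_0$ with the following property. Fix $d\ge d_0$ and put $\varepsilon_d=d^{-1/4}(\log d)^C$. There is $c(d)>0$ such that, with probability tending to one as $n\to\infty$, both statements below hold.*

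*(a) If any set of at most $c(d)n$ points is moved to arbitrary positions in the cube, every shortest tour of the new configuration is within $\varepsilon_d$ of $\widehat G$. In particular,*
$$\max_{1\le i\le n}d_n(\widehat G_i,\widehat G)\le\varepsilon_d .$$

*(b) Every tour $G$ with $\psi(G)\le(1+d^{-2})\psi(\widehat G)$ satisfies $d_n(G,\widehat G)\le\varepsilon_d$.*

The proof requires a precise estimate of the constant $\beta_d=\lim_n n^{-(1-1/d)}\psi(\widehat G)$ of Beardwood, Halton and Hammersley [6]. Let $\omega_d$ be the volume of the unit ball and let $\gamma$ be Euler's constant.

**Theorem 1.1.3.** *There is an absolute constant $C$ such that, as $d\to\infty$,*
$$\beta_d=\omega_d^{-1/d}\left(1+\frac{2-\log2-2\gamma}{d}+O\Big(\frac{(\log d)^C}{d^2}\Big)\right).$$

By Stirling's formula, $\omega_d^{-1/d}=\sqrt{d/(2\pi e)}\,(\pi d)^{1/(2d)}(1+O(d^{-2}))$. Thus Theorem 1.1.3 is the conjecture of Cerf et al. [8, equation (2)], apart from the logarithmic factor in the error term.

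We do not prove that, for fixed $d$, one ball of arbitrarily small radius suffices.

Section 1.4 reduces the stability statements to statements about near-optimal tours. Section 2 contains two deterministic tools, and Section 3 applies them. Two geometric lemmas are proved in Section 4.

### 1.2 Literature review

The closest work is [9]. From it we take the plan of converting each perturbed optimizer into a near-optimal "sister" tour for the original points. There the near-optimal set is controlled by Sudakov minoration, which bounds the expected square root of a metric entropy.

We use shattering instead. Our counting lemma adapts the separating-tree argument of Mendelson and Vershynin [14], which descends from Pajor's form of the Sauer–Shelah lemma. Related covering bounds for partially defined functions appear in [4]. Our probability estimate is a many-coordinate relative of the isolation lemmas of [15, 7].

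Theorem 1.1.2(b) is an approximate form of the *asymptotic essential uniqueness* of Aldous [1]. That property is known for random assignment [1] and for minimum spanning trees [2], and is conjectured for the Euclidean tour. Su [20] recently gave a central limit theorem for the planar tour length, by a method that works with optimal values and does not localize the optimizer.

For independent edge lengths, the cavity equations for tours were studied by Krauth and Mézard [13]. Rigorous results include [22, 23, 11]. The large-$d$ limit of these equations, and its explicit solution, appear non-rigorously in [8]. The use of a cavity solution as an optimality certificate on an infinite tree is due to Aldous [1]. For assignment, the locality of that solution was established in [5, 19].

For Euclidean tours, Rhee [18] proved that $\beta_d\sim\sqrt{d/(2\pi e)}$. The branching approximation of high-dimensional Poisson points is due to Penrose [17], and a $1/d$ correction for spanning trees is derived from it in [21]. To join paths into a tour, we combine the container algorithm of Kleitman and Winston [12] with a Bessel-function eigenvalue bound of the kind used in [16].

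### 1.3 Notation

The letters $C,c$ denote positive constants that may change from line to line. They may depend on $d$ in Sections 1.4 and 3.1, and are absolute in Sections 3.2, 3.3 and 4. In the latter sections $d$ is large, and $\widetilde O(a)$ denotes a quantity of absolute value at most $a(\log d)^C$.

"With high probability" refers to $n\to\infty$ with $d$ fixed. We write $x^\pm=\max(\pm x,0)$, and $\min^{(2)}$ for the second smallest member of a family. The variable $\Gamma_k$ is a sum of $k$ independent standard exponentials.

We use Few's bound [10]: any $m$ points of $[0,1]^d$ lie on a closed path of length at most $C(d)m^{1-1/d}$.

### 1.4 Theoretical framework

Let $\mathcal N(\theta)=\{G:\psi(G)\le\psi(\widehat G)+\theta\}$. For a set $\mathcal A$ of tours, let $P(\mathcal A,\varepsilon)$ be the largest size of a subset whose pairwise distances exceed $\varepsilon$. Then $\mathcal A$ is covered by $P(\mathcal A,\varepsilon)$ balls of radius $\varepsilon$. The case $m=1$ of the following construction is from [9].

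**Lemma 1.4.1.** *Move $m\le n-3$ of the points within the cube, and let $G'$ be a shortest tour of the new configuration. Then some $G^*\in\mathcal N(Cm^{1-1/d})$ satisfies $|G^*\Delta G'|\le6m$. If only $X_i$ is moved, to $X_i'$, one can take $G^*\in\mathcal N(2\rho_i+2\rho_i')$, where $\rho_i$ and $\rho_i'$ are the distances from $X_i$ and $X_i'$ to $\{X_j:j\ne i\}$.*

*Proof.* Skipping a point does not lengthen a tour. Inserting a point next to its nearest neighbor costs at most twice the distance between them. Inserting $m$ points consecutively, in the order given by Few's bound, costs at most $Cm^{1-1/d}$.

Skip the moved points in $\widehat G$ and insert them at their new positions. This bounds the length of $G'$ in the new configuration. Now skip them in $G'$ and insert them at their old positions, obtaining $G^*$. Each skip or insertion changes three edges. ∎

The main estimate in fixed dimension requires no smoothness of the sampling law.

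**Theorem 1.4.2.** *Let $X_1,\dots,X_n$ be independent, with densities on $[0,1]^d$ bounded by $\phi$. There are $C,c>0$, depending only on $d$ and $\phi$, such that for $\varepsilon\in(0,1/2]$, $1\le A\le n$, and integers $k$ with $\log k\ge\varepsilon^{-C}A$,*
$$\mathbb P\Big(P\big(\mathcal N(An^{-1/d}),\varepsilon\big)\ge k\Big)\le\Big(\frac{\varepsilon^{-C}A}{\log k}\Big)^{c\log k/\log(1/\varepsilon)}+\exp(-\varepsilon^Cn).$$

This is proved in Section 3.1.

*Proof of Theorem 1.1.1.* We choose a large $C_1$, and then $C_2$ large in terms of $C_1$. Let $k\le n$ satisfy
$$\log k\ge u_0:=\varepsilon^{-C_2p}(\log(1/\eta))^{1/d},$$
and put $A=\varepsilon^{C_1p}\log k$. Then $1\le A\le n$ and $6/n\le\varepsilon/2$.

A ball of radius $t\le\sqrt d$ centered in the cube meets the cube in volume at least $ct^d$. Hence
$$\mathbb P(2\rho_i+2\rho_i'>An^{-1/d})\le2e^{-cA^d}.$$
By Markov's inequality, this event occurs for more than $\eta n$ indices with probability at most $2\eta^{-1}e^{-cA^d}$. That is at most $k^{-p-1}$, because for large $C_2$ we have both $cA^d/2\ge\log(2/\eta)$ and $cA^d/2\ge cA^2/2\ge(p+1)\log k$.

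If it occurs for at most $\eta n$ indices, Lemma 1.4.1 gives
$$K_n(\varepsilon,\eta)\le P(\mathcal N(An^{-1/d}),\varepsilon/2).$$
Apply Theorem 1.4.2 at radius $\varepsilon/2$. Its first term is at most $k^{-p-1}$ if $C_1$ is large. Its second term is at most $\exp(-(\varepsilon/2)^Ck)\le k^{-p-1}$ if $C_2$ is large.

Thus $\mathbb P(K_n\ge k)\le3k^{-p-1}$ whenever $\log k\ge u_0$, the case $k>n$ being trivial. Summing gives $\mathbb EK_n^p\le e^{pu_0}+3p\sum_kk^{-2}$, which implies the theorem. ∎

*Proof that Theorem 1.1.2(b) implies (a).* With high probability $\psi(\widehat G)\ge\beta_dn^{1-1/d}/2$. If $c(d)$ is small enough, every sister tour in Lemma 1.4.1 with $m\le c(d)n$ satisfies the hypothesis of (b), and $6m/n\le d^{-1/4}$. Apply the triangle inequality and increase the absolute constant in $\varepsilon_d$. ∎

## 2 Main abstract results

### 2.1 A general result to bound packing numbers

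Consider a finite family $\mathcal F$ of words of equal length over $\Sigma\cup\{*\}$, where $*$ marks an undefined entry. A *cube* is a set $T$ of coordinates together with a two-element set $\Sigma_j\subseteq\Sigma$ for each $j\in T$. Its dimension is $|T|$. The family *shatters* the cube if every element of $\prod_{j\in T}\Sigma_j$ is the restriction of a word in $\mathcal F$. Let $S(\mathcal F)$ be the number of shattered cubes, including the empty one.

**Lemma 2.1.1.** *Suppose every word of $\mathcal F$ has at most $m$ stars, and any two distinct words carry different letters of $\Sigma$ in more than $2m$ coordinates. Then $S(\mathcal F)\ge|\mathcal F|^{1/2}$.*

*Proof.* We use induction on $|\mathcal F|$, the case $|\mathcal F|\le1$ being clear. Let $p_j(a)$ be the fraction of words with entry $a$ at $j$. Two independent uniform words are distinct with probability at least $1/2$, so
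$$\sum_j\sum_{a\ne b\in\Sigma}p_j(a)p_j(b)>m\ge\sum_jp_j(*).$$
Choose $j$ with $\sum_{a\ne b\in\Sigma}p_j(a)p_j(b)>p_j(*)$. Then
$$\Big(\sum_{a\in\Sigma}\sqrt{p_j(a)}\Big)^2\ge1-p_j(*)+\sum_{a\ne b\in\Sigma}p_j(a)p_j(b)>1 .$$

Let $\mathcal F_a$ be the subfamily with letter $a$ at $j$. It is a proper subfamily, since at least two letters occur at $j$. A cube shattered by exactly $r\ge1$ of these subfamilies does not use coordinate $j$. The family $\mathcal F$ shatters this cube and $\binom r2$ extensions of it to $j$. Since $1+\binom r2\ge r$,
$$S(\mathcal F)\ge\sum_aS(\mathcal F_a)\ge\sum_a|\mathcal F_a|^{1/2}\ge|\mathcal F|^{1/2}.\qquad∎$$

### 2.2 A general result to bound diameters

Give the edges of a graph real costs $w_{uv}$ and its vertices real potentials $y_u$. The *slack* of an edge is $s_{uv}=w_{uv}-y_u-y_v$. Fix $\kappa>0$ and $m\ge1$. An edge is *nearly tight* if $|s_{uv}|\le\kappa$. A vertex is *exceptional* unless its component in the graph of nearly tight edges is a tree with at most $m$ vertices.

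**Lemma 2.2.1.** *On the complete graph on $[n]$, let $b$ be the number of exceptional vertices, and put $D=2\sum_uy_u-\sum_es_e^-$. Every tour has cost at least $D$. If $G$ and $G'$ have cost at most $D+t$, then*
$$|G\Delta G'|\le2b+8mt/\kappa.$$

*Proof.* Tours are 2-regular, so
$$\sum_{e\in G}w_e-D=\sum_{e\in G}s_e^++\sum_{e\notin G}s_e^-\ge0.$$
Adding this identity for $G$ and $G'$ gives $\sum_{e\in G\Delta G'}|s_e|\le2t$. So at most $2t/\kappa$ edges of $G\Delta G'$ fail to be nearly tight. Mark their endpoints.

All degrees in $G\Delta G'$ belong to $\{0,2,4\}$. Let $u$ be a non-exceptional vertex of positive degree. Its nearly tight component contains a marked vertex. Otherwise the component of $u$ in $G\Delta G'$ would be a subgraph of a finite tree and would have minimum degree at least two.

Hence at most $b+4mt/\kappa$ vertices have positive degree, and the bound follows. ∎

## 3 Applications

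### 3.1 Traveling salesman problem in fixed dimension

We prove Theorem 1.4.2, allowing constants to depend on $d$ and $\phi$. Multiply all lengths by $n^{1/d}$. The densities are now at most $\phi/n$, and the set of interest is $\mathcal N=\mathcal N(A)$.

By Few's bound, every $G\in\mathcal N$ has length at most $Cn$. We can therefore choose $R=C/\varepsilon\ge1$ so that, in each $G\in\mathcal N$, at most $\varepsilon n/64$ vertices meet an edge longer than $R$.

For a pair of indices $\pi=\{a,b\}$, put $g_\pi(x)=\|x-X_a\|+\|x-X_b\|$. Given $M\ge1$ and $\alpha\in(0,1)$, call $j$ *good* if:

1. at most $M$ other points lie within $3R$ of $X_j$;
2. no other point lies within $\alpha$ of $X_j$;
3. $\|\nabla(g_\pi-g_{\pi'})(X_j)\|\ge\alpha$ for all distinct pairs $\pi,\pi'$ of other points lying within $R$ of $X_j$.

**Lemma 3.1.1.** *One can choose $M,\alpha^{-1}\le\varepsilon^{-C}$ so that the event $\Omega$ that all but at most $\varepsilon n/64$ indices are good has probability at least $1-\exp(-\varepsilon^Cn)$.*

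*Proof.* Conditions 1 and 2 fail with probability at most $CR^d/M$ and $C\alpha^d$ respectively.

For condition 3, take $a\in\pi\setminus\pi'$ and condition on all points except $X_a$. Failure confines the direction of $X_j-X_a$ to a cap of measure at most $C\alpha$. This has probability at most $CR^d\alpha/n$. Summing over the three or four indices involved, all of whose points must lie within $R$ of $X_j$, gives $CR^{4d}\alpha$. We can thus make the total failure probability at most $\varepsilon/128$.

Removing or adding a point $x$ can change the status of another index $j$ only if $X_j$ is within $3R$ of $x$ and has at most $M+1$ other points within $3R$. Covering the ball about $x$ by $C$ sets of diameter $3R$ shows that there are at most $CM$ such indices. The bounded differences inequality gives $\mathbb P(\Omega^c)\le\exp(-c\varepsilon^2n/M^2)$. ∎

Encode each $G\in\mathcal N$ by a word of length $n$. Its $j$th letter is the pair of neighbors of $j$ in $G$, provided that $j$ is good and both neighbors are within $R$. Otherwise the entry is $*$. Call $T\subseteq[n]$ *free* if these words shatter a cube on $T$ all of whose letters are pairs disjoint from $T$.

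**Lemma 3.1.2.** *A fixed set $T$ of size $t\ge1$ is free with probability at most $(\varepsilon^{-C}A/t)^t$.*

*Proof.* Condition on the points indexed outside $T$. Call two distinct pairs $(\pi^+,\pi^-)$ of these points *admissible* if their points are mutually within $2R$, and each has at most $M$ conditioned points within $2R$. There are at most $nM^3$ admissible choices. By condition 1, a cube witnessing freeness uses only admissible choices.

For an admissible choice put $u=g_{\pi^+}-g_{\pi^-}$. Let $\mathcal D$ be the set of $x$ such that $\|\nabla u(x)\|\ge\alpha$ and the distances from $x$ to the points of $\pi^+\cup\pi^-$ lie in $[\alpha,R]$. We claim that, for Borel $B\subseteq\mathbb R$,
$$\operatorname{Vol}\{x\in\mathcal D:u(x)\in B\}\le CR^d\alpha^{-3}|B|.\tag{3.1.1}$$
Tile space by boxes of side $c\alpha^2$. At most $C(R/\alpha^2)^d$ boxes meet $\mathcal D$. On each of them the Hessian of $u$ has norm at most $8/\alpha$, so some partial derivative has absolute value at least $\alpha/(2\sqrt d)$ throughout the box. Integrating first in that direction bounds the contribution of the box by $C\alpha^{2(d-1)}|B|/\alpha$. This proves (3.1.1).

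Now fix an admissible choice $(\pi_j^+,\pi_j^-)$ for each $j\in T$, with associated $u_j$ and $\mathcal D_j$. For $\sigma\in\{\pm1\}^T$, consider the tours in which each $j\in T$ has neighbors $\pi_j^{\sigma_j}$. We may assume such tours exist for every $\sigma$, since otherwise the cube cannot be shattered. The shortest one has length
$$L_\sigma+\sum_{j\in T}g_{\pi_j^{\sigma_j}}(X_j),$$
where $L_\sigma$ depends only on the conditioned points.

If the cube is shattered, all these lengths are within $A$ of each other, and $X_j\in\mathcal D_j$ for each $j$. So the vector $(u_j(X_j))_{j\in T}$ lies in
$$\{v\in\mathbb R^T:\ |L_\sigma-L_{-\sigma}+\sigma\cdot v|\le A\text{ for every }\sigma\}.$$
This set has $\ell_1$-diameter at most $2A$, and hence volume at most $(4A)^t/t!$. By independence and (3.1.1), the cube is shattered with conditional probability at most $(CR^d\alpha^{-3}/n)^t(4A)^t/t!$. Sum over the at most $(nM^3)^t$ choices. ∎

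*Proof of Theorem 1.4.2.* Suppose that $\Omega$ holds and that $\mathcal N$ contains $k$ tours at mutual distances greater than $\varepsilon$. Each of their words has at most $\varepsilon n/32$ stars. Any two of the tours have different neighbor pairs at more than $\varepsilon n/2$ vertices. Their words therefore carry different non-star letters in at least $7\varepsilon n/16$ coordinates.

Sample $q=\lceil300\varepsilon^{-1}\log k\rceil$ coordinates uniformly with replacement, independently of the points. By Chernoff's bounds, each of the following events has probability at most $k^{-3}$:

- a given sampled word has more than $\varepsilon q/16$ stars;
- two given sampled words have at most $\varepsilon q/8$ non-star disagreements.

So with probability at least $1/2$, Lemma 2.1.1 applies to the $k$ sampled words.

In that case let $\ell\ge1$ be the largest dimension of a cube they shatter. Each coordinate offers at most $M^4$ two-letter sets, so $\sqrt k\le(eqM^4/\ell)^\ell$. With $x=(\log k)/\ell$, this gives $x/2\le\log(\varepsilon^{-C}x)$. Therefore $\ell\ge c\log k/\log(1/\varepsilon)$.

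The $\ell$ positions of this cube correspond to distinct vertices, since repeated coordinates always carry equal letters. The two letters at each vertex mention at most four other vertices. The graph of these mentions on the $\ell$ vertices has at most $4\ell$ edges. By Turán's theorem it has an independent set of size at least $\ell/9$, and every subset of that set is free.

Take $t=\lceil c'\log k/\log(1/\varepsilon)\rceil$ with $c'$ small. A union bound over sets of $t$ sampled positions, with Lemma 3.1.2, gives
$$\tfrac12\,\mathbb P\big(\Omega,\ P(\mathcal N,\varepsilon)\ge k\big)\le\binom qt\Big(\frac{\varepsilon^{-C}A}{t}\Big)^t\le\Big(\frac{\varepsilon^{-C'}A}{\log k}\Big)^t.$$
Together with Lemma 3.1.1, this proves the theorem. ∎

### 3.2 The Poisson weighted infinite tree

We now construct potentials for Lemma 2.2.1, first on a tree. The parameters for the rest of the paper are
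$$W=10\log d,\quad V=3W^2,\quad h=\lfloor d/\log d\rfloor,\quad\kappa=d^{-1/2},\quad m=\lceil d^{1/4}\rceil,$$
and we write $\mu=2-\log2-2\gamma$.

Let $\mathbb T$ be the tree with root $o$ in which the weights $\xi$ of the edges from each vertex to its children form independent rate-one Poisson processes on $(0,\infty)$. For adjacent $u,v$, let $\mathbb T_{u\to v}$ be the component of $u$ after deleting $uv$, rooted at $u$. The Mecke formula for Poisson processes gives, for $F\ge0$,
$$\mathbb E\sum_{w\sim o}F(\xi_{ow},\mathbb T_{o\to w},\mathbb T_{w\to o})=\int_0^\infty\mathbb EF(x,\mathbb T,\mathbb T')\,dx,\tag{3.2.1}$$
where $\mathbb T'$ is an independent copy of $\mathbb T$.

The symmetry of this formula implies the *mass transport principle* [3, Section 2]:
$$\mathbb E\sum_vF(\mathbb T,o,v)=\mathbb E\sum_vF(\mathbb T,v,o)$$
for nonnegative isomorphism-invariant $F$. In particular, a property that holds almost surely at the root holds almost surely at every vertex.

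For a positive integrable function $Y$ of a rooted weighted tree, define
$$(\Phi Y)(\mathbb T)={\min_{w\sim o}}^{(2)}\ \frac{\xi_{ow}}{Y(\mathbb T_{w\to o})}.$$
The ratios form a Poisson process of rate $\mathbb EY$. Hence $\Phi Y$ has the law of $\Gamma_2/\mathbb EY$, and $\mathbb E\Phi Y=2/\mathbb EY$. The map $\Phi$ reverses order.

**Lemma 3.2.1.** *There is a function $Z$, with the law of $\Gamma_2/\sqrt2$, such that $\Phi Z=Z$ almost surely. If $\widehat Z_0=\sqrt2$ and $\widehat Z_{j+1}=W\wedge\Phi\widehat Z_j$, then $\mathbb E|Z-\widehat Z_h|\le C/h$.*

*Proof.* Suppose $Y,Y'$ have mean $\sqrt2$ and $\mathbb E|Y-Y'|=2\sqrt2\,x$, so that $x\le1$. Then
$$\mathbb E(\Phi Y\wedge\Phi Y')\ge\mathbb E\Phi(Y\vee Y')=\frac{\sqrt2}{1+x}.$$
Since $\Phi Y$ and $\Phi Y'$ also have mean $\sqrt2$, it follows that
$$\mathbb E|\Phi Y-\Phi Y'|\le2\sqrt2\,\frac{x}{1+x}.\tag{3.2.2}$$
The iterates $Z_j=\Phi^j(\sqrt2)$ therefore satisfy $\mathbb E|Z_j-Z_l|\le2\sqrt2/(j+1)$ for $l\ge j$. Their $L^1$ limit $Z$ has the stated law, and it is a fixed point by (3.2.2).

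Put $\Delta_j=\mathbb E|Z_j-\widehat Z_j|$, $a=\mathbb E(Z_j\wedge\widehat Z_j)$ and $b=\mathbb E(Z_j\vee\widehat Z_j)$. Then $b-a=\Delta_j$ and $b\ge\sqrt2$. As long as $\Delta_j\le0.4$,
$$\Delta_{j+1}\le\frac2a-\frac2b+\mathbb E(Z_{j+1}-W)^+\le\Delta_j+\Delta_j^2+d^{-3}.$$
By induction $\Delta_j\le2jd^{-3}$ for $j\le d$, which completes the proof. ∎

Put $Z_{u\to v}=Z(\mathbb T_{u\to v})$. By (3.2.1) and mass transport, almost surely
$$Z_{u\to v}={\min_{w\sim u,\,w\ne v}}^{(2)}\ \xi_{uw}/Z_{w\to u}\qquad\text{for all adjacent }u,v.$$
Order the ratios $\xi_{uw}/Z_{w\to u}$, over all $w\sim u$, as $R_1(u)<R_2(u)<\cdots$. This gives each edge a *rank* at $u$. At the root, the ratios form a Poisson process of rate $\sqrt2$.

If $uv$ has rank 1 or 2 at $u$, then $Z_{u\to v}=R_3(u)$. Otherwise $Z_{u\to v}=R_2(u)$. It follows that
$$H=\{uv:\xi_{uv}<Z_{u\to v}Z_{v\to u}\}$$
consists, at every vertex, of exactly the edges of ranks 1 and 2.

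Let $Z'$ be an independent copy of $Z$. By (3.2.1) and $\mathbb E\log\Gamma_3=3/2-\gamma$,
$$\frac12\mathbb E\sum_{w:\,ow\in H}\log\xi_{ow}=\frac12\mathbb E\int_0^{ZZ'}\log x\,dx=\sqrt2\,\mathbb E[Z\log Z]-1=\mu.\tag{3.2.3}$$

Define potentials and slacks by
$$y_u=\tfrac12\log\big(R_2(u)R_3(u)\big),\qquad s_{uv}=\log\xi_{uv}-y_u-y_v.$$
If $uv$ has rank $k$ at $u$ and rank $l$ at $v$, then $\xi_{uv}^2=R_k(u)Z_{u\to v}\,R_l(v)Z_{v\to u}$. Hence
$$s_{uv}=\sigma_k(u)+\sigma_l(v),\qquad \sigma_k=\begin{cases}\frac12\log(R_1/R_2),&k=1,\\0,&k=2,3,\\\frac12\log(R_k/R_3),&k\ge4.\end{cases}\tag{3.2.4}$$
Both summands are nonpositive on $H$, and both are nonnegative off $H$.

Call an edge *tight* if its slack is zero. Equivalently, its two ranks are $(2,2)$ or $(3,3)$. The tight component $\mathcal C$ of the root is thus a path along which these two types alternate.

**Lemma 3.2.2.** $\mathbb P(|\mathcal C|>m)\le16/m$.

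*Proof.* On a tight edge, $\xi_{uv}/(Z_{u\to v}Z_{v\to u})$ equals $R_2/R_3$ at both ends, or equals $R_3/R_2$ at both ends. So $R_2/R_3$ is constant on $\mathcal C$. Its value $Q$ at the root has density $2q$ on $(0,1)$.

Let $v_1$ be the neighbor of $o$ of a fixed rank, either 2 or 3. Let $v_{k+1}$ be the child of $v_k$ with the second smallest ratio among the children. Let $U_k$ be the smallest of these ratios divided by the second smallest. We claim that the $U_k$ are independent uniform variables, independent of $Q$.

Let $\mathbb P^*$ be the law of $\mathbb T$ reweighted by $Z/\sqrt2$. The pairs $(\xi_{ow}/Z_{w\to o},\mathbb T_{w\to o})$ form a Poisson process of intensity $\sqrt2\,dx\otimes\mathbb P^*$. So the subtrees, listed by rank, are independent with law $\mathbb P^*$, and are independent of the ratios.

Since $Z=R_2(o)$, the same statement about the subtrees holds under $\mathbb P^*$. The quotient $R_1/R_2$ is uniform and independent of $R_2$, so it remains uniform under $\mathbb P^*$. Induction down the ray proves the claim.

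A tight path leaving $o$ must follow one of these two rays. At every second step it enters $v_k$ through an edge of rank 2, and then $U_k=R_1(v_k)/R_3(v_k)<Q$. So a tight path of $2l$ edges leaves $o$ with probability at most $2\mathbb EQ^l=4/(l+2)$. Take $l=\lfloor m/4\rfloor$. ∎

We next define local versions of these objects. The definitions apply both to $\mathbb T$ and to a weighted complete graph. Start with $\widehat Z^0_{u\to v}=\sqrt2$, iterate
$$\widehat Z^{j+1}_{u\to v}=W\wedge{\min_{w\sim u,\,w\ne v}}^{(2)}\ \xi_{uw}/\widehat Z^j_{w\to u},$$
and write $\widehat Z_{u\to v}=\widehat Z^h_{u\to v}$. On the tree this equals $\widehat Z_h(\mathbb T_{u\to v})$.

Let $\widehat R_k(u)$ be the $k$th smallest of the ratios $\xi_{uw}/\widehat Z_{w\to u}$, and let $\tau(x)$ be the point of $[1/d,W]$ nearest to $x$. Set
$$\widehat y_u=\tfrac12\log\big(\tau(\widehat R_2(u))\,\tau(\widehat R_3(u))\big),\qquad\widehat s_{uv}=\log\xi_{uv}-\widehat y_u-\widehat y_v,$$
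$$D_u=2\widehat y_u-\tfrac12\sum_{w\sim u}\widehat s_{uw}^{\,-},\qquad\widehat H=\{uv:\xi_{uv}<\widehat Z_{u\to v}\widehat Z_{v\to u}\}.$$
From now on, "nearly tight" and "exceptional" refer to the slacks $\widehat s$.

Call an edge *short* if $\xi\le V$, and let $N_u$ be the number of short edges at $u$. An edge that is not short has ratio greater than $W$ in every iteration, has $\widehat s>1$, and is not in $\widehat H$.

Let $\mathcal B(u)$ be the rooted weighted graph of short edges induced on the vertices within $2h$ short steps of $u$. Since $h+m+2\le2h$, this graph determines $D_u$, the edges of $\widehat H$ at $u$, and whether $u$ is exceptional.

Finally, put $f(x)=d(x^{1/d}-1)$ and $\bar f(x)=f(x\vee d^{-1})$. Then $\log x\le f(x)\le\bar f(x)$, and Taylor's formula gives
$$\sup_{0<x\le V}|\bar f(x)|=\widetilde O(1),\qquad\int_0^V|\bar f(x)-\log x|\,dx=\widetilde O(1/d).\tag{3.2.5}$$

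**Proposition 3.2.3.** *On $\mathbb T$:*

*(i) $\mathbb ED_o\ge\mu-\widetilde O(1/d)$;*

*(ii) $\mathbb E|\deg_{\widehat H}(o)-2|=\widetilde O(1/d)$ and $\frac12\mathbb E\sum_{w:\,ow\in\widehat H}\bar f(\xi_{ow})\le\mu+\widetilde O(1/d)$;*

*(iii) $\mathbb P(o\text{ is exceptional})=\widetilde O(d^{-1/4})$.*

*Proof.* Put $e_u=|y_u-\widehat y_u|$, $a=\mathbb E(Z\wedge\widehat Z_h)$ and $b=\mathbb E(Z\vee\widehat Z_h)$. Both $R_k(o)$ and $\widehat R_k(o)$ lie between the $k$th ratios computed with $Z\vee\widehat Z_h$ and with $Z\wedge\widehat Z_h$. These have the laws of $\Gamma_k/b$ and $\Gamma_k/a$. Therefore
$$\mathbb E|\log R_k(o)-\log\widehat R_k(o)|\le\log(b/a)\le C/h.$$
The map $\tau$ is 1-Lipschitz on the logarithmic scale, and $\mathbb E|\log R_k(o)-\log\tau(R_k(o))|\le Cd^{-2}$ for $k=2,3$. Hence $\mathbb Ee_o=\widetilde O(1/d)$. Clearly also $\mathbb Ee_o^2=\widetilde O(1)$.

Since $N_o$ is Poisson with mean $V$, we have $\mathbb E[N_o^2;N_o>2V]\le d^{-2}$. Splitting according to whether $N_o>2V$, and using Cauchy–Schwarz, gives $\mathbb E[e_oN_o]=\widetilde O(1/d)$.

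(i) By the signs in (3.2.4), mass transport along $H$, and (3.2.3),
$$\mathbb E\Big[2y_o-\tfrac12\sum_{w\sim o}s_{ow}^-\Big]=\mathbb E\Big[2y_o+\tfrac12\sum_{w:\,ow\in H}(\log\xi_{ow}-y_o-y_w)\Big]=\mu.$$
Also $\widehat s_{ow}^{\,-}\le s_{ow}^-+(e_o+e_w)\mathbf 1\{ow\text{ is short}\}$. Another mass transport gives $\mathbb ED_o\ge\mu-2\mathbb Ee_o-\mathbb E[e_oN_o]$.

(ii) By (3.2.1) and Lemma 3.2.1, the expected number of edges of $H\Delta\widehat H$ at $o$ is
$$\mathbb E|ZZ'-\widehat Z_h\widehat Z_h'|=\widetilde O(1/d),$$
where primes refer to an independent tree. This gives the degree bound.

By the same estimate, (3.2.1) and (3.2.5), we may replace $\widehat H$ by the short edges of $H$, and then replace $\bar f$ by $\log$, with total expected error $\widetilde O(1/d)$. Adding the other edges of $H$ only increases the sum. Now apply (3.2.3).

(iii) Call $u$ *irregular* if $e_u>\kappa$ or $\min(|\sigma_1(u)|,\sigma_4(u))\le3\kappa$. At the root, $R_1/R_2$ and $R_3/R_4$ have densities bounded by 3. Together with Markov's inequality for $e_o$, this shows that $o$ is irregular with probability $\widetilde O(d^{-1/2})$.

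Call $u$ *spoiled* if it is irregular or is joined to an irregular vertex by a short edge. By mass transport,
$$\mathbb P(o\text{ is spoiled})\le\mathbb E[1+N_o;\ o\text{ is irregular}]=\widetilde O(d^{-1/2}).$$

A nearly tight edge at an unspoiled vertex is short, so neither of its ends is irregular. It therefore has $|s|\le3\kappa$, and (3.2.4) shows that it is tight. Consequently $o$ is not exceptional if $|\mathcal C|\le m$ and $\mathcal C$ has no spoiled vertex.

Let each spoiled vertex send unit mass to every vertex of its tight component, provided that the component has at most $m$ vertices. Mass transport and Lemma 3.2.2 give
$$\mathbb P(o\text{ is exceptional})\le16/m+m\,\mathbb P(o\text{ is spoiled})=\widetilde O(d^{-1/4}).\qquad∎$$

### 3.3 Traveling salesman problem in high dimension

Return to uniform points in $[0,1]^d$. Give the complete graph on $[n]$ the weights $\xi_{uv}=n\omega_d\|X_u-X_v\|^d$. With $r=(n\omega_d)^{-1/d}$, an edge has length $r(1+f(\xi)/d)$. Hence
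$$\psi(G)=r\Big(n+\frac{f(G)}d\Big),\qquad\text{where }f(G)=\sum_{e\in G}f(\xi_e).\tag{3.3.1}$$

The next two lemmas are proved in Section 4. Put $\Theta_u=1+\sum_{w:\,\xi_{uw}\le V}(1+|\log\xi_{uw}|)$.

**Lemma 3.3.1.** *Let $d$ be large, and let $F$ be a measurable function of rooted weighted graphs with $|F(\mathcal B(u))|\le d\,\Theta_u$. As $n\to\infty$, the average $n^{-1}\sum_uF(\mathcal B(u))$ converges in probability to a constant. This constant is within $d^{-2}$ of the expectation of $F(\mathcal B(o))$ on $\mathbb T$.*

**Lemma 3.3.2.** *Let $d$ be large. With high probability, for every $j\in[n/d^2,n]$, every set of $j$ vertices spans an edge of weight at most $1000(n/j)^3$.*

By Lemma 3.3.1, the estimates of Proposition 3.2.3 hold with high probability for the corresponding averages over $u\in[n]$. Likewise, at most $2n/d^2$ of the graphs $\mathcal B(u)$ contain a cycle. We work on these events and on the event of Lemma 3.3.2.

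**Proposition 3.3.3.** *For large $n$, we have $f(\widehat G)\le n(\mu+\widetilde O(1/d))$.*

*Proof.* Delete $\widetilde O(n/d)$ edges of $\widehat H$ so that all degrees are at most two. Then delete one edge from each cycle. There are at most $n/h$ cycles with more than $h$ vertices, and at most $2n/d^2$ others.

What remains is a spanning family of $\widetilde O(n/d)$ disjoint paths, counting isolated vertices as paths. By Proposition 3.2.3(ii) and (3.2.5), its total $f$-cost is at most $n(\mu+\widetilde O(1/d))$.

While there are $j\ge2$ paths, choose one end of each and join the closest two chosen ends. Finally, close the last path into a tour. For $j\ge n/d^2$, Lemma 3.3.2 bounds the cost of the new edge by $f(1000d^6)\le C\log d$. These steps cost $\widetilde O(n/d)$ in total.

For smaller $j$ we compare volumes. If $j$ points of the cube have minimum distance $\ell$, then $j\omega_d(\ell/2)^d\le(1+\ell)^d$. For $j\ge4^d/\omega_d$ this forces $\ell\le1$, and then $\ell\le4r(n/j)^{1/d}$. These steps cost at most
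$$\sum_{j\le n/d^2}4d\,(n/j)^{1/d}\le Cn/d.$$
The number of remaining edges is bounded in terms of $d$, and each costs at most $d^{3/2}/r=o(n)$. ∎

*Proof of Theorems 1.1.2(b) and 1.1.3.* Apply Lemma 2.2.1 with costs $\log\xi_e$ and potentials $\widehat y_u$. Here
$$D=\sum_uD_u\ge n(\mu-\widetilde O(1/d)),\qquad b=\widetilde O(nd^{-1/4}).$$
Since $f\ge\log$, we have $f(\widehat G)\ge D$. With Proposition 3.3.3, this gives $f(\widehat G)=n(\mu+\widetilde O(1/d))$. Theorem 1.1.3 now follows from (3.3.1).

Suppose that $\psi(G)\le(1+d^{-2})\psi(\widehat G)$. By (3.3.1), $f(G)\le f(\widehat G)+2n/d$. Both tours therefore have logarithmic cost at most $D+t$, with $t=\widetilde O(n/d)$. Lemma 2.2.1 yields
$$|G\Delta\widehat G|\le2b+8mt/\kappa=\widetilde O(nd^{-1/4}).$$
The events used do not depend on $G$, so this holds for all such tours at once. ∎

## 4 Appendix

### 4.1 Local structure of points in high dimension

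*Proof of Lemma 3.3.1.* Rescale by $n^{1/d}$. Then $\mathcal B(u)$ is determined by the points within a distance of $X_u$ that does not depend on $n$. The configurations seen in these windows from $X_1$ and $X_2$ converge jointly, in total variation, to two independent unit-intensity Poisson configurations, each with a point added at the origin.

The third moment of $\Theta_1$ is bounded in $n$. So the mean of the average converges and its variance tends to zero. The limit is the expectation of $F$ at the origin of the Poisson configuration, with weights $\omega_d\|x-x'\|^d$.

Let $\varrho$ be the radius of a ball of volume $V$. Run a branching random walk from the origin for $2h+1$ generations. The children of each particle form an independent unit-intensity Poisson process in the $\varrho$-ball about it. The weighted family tree has the law of the first $2h+1$ generations of the short-edge component of $o$ in $\mathbb T$.

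The breadth-first exploration of the Poisson configuration can be realized by discarding each particle born inside a previously explored ball, together with its descendants. The two versions of $\mathcal B(o)$ therefore agree unless two particles at tree distance at least two lie within $\varrho$ of each other.

Given the unweighted family tree, the difference between two such particles is $\varrho(U+Y)$. Here $U$ is uniform in the unit ball, and $Y$ is an independent sum of at least one such vector. The density of $Y$ is at most $1/\omega_d$, so $\mathbb P(\|Y\|\le1/2)\le2^{-d}$. Two unit balls whose centers are more than $1/2$ apart intersect inside a ball of radius $\sqrt{15/16}$. Hence
$$\mathbb P(\|U+Y\|\le1)\le2^{-d}+(15/16)^{d/2}.$$

The total number of particles has second moment at most $(V+1)^{4h+4}=e^{o(d)}$. So the coupling fails with probability at most $e^{-cd}$. In both models $\mathbb E\Theta_o^2=\widetilde O(1)$, and Cauchy–Schwarz completes the proof. ∎

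### 4.2 Close pairs in arbitrary subsets

*Proof of Lemma 3.3.2.* Fix $j$, and put
$$\delta=\Big(\frac{j}{4en}\Big)^2,\qquad v=\frac{1000}{n}\Big(\frac nj\Big)^3.$$
Let $B_x$ be the closed ball of volume $v$ about $x$, and let $\ell$ be its radius. For large $n$ we have $(1+\ell)^d\le2$, uniformly in $j$. Below, $|A|$ denotes the volume of a subset $A$ of the cube.

*Step 1.* We show that every Borel set $A\subseteq[0,1]^d$ with $|A|\ge\delta$ contains a point $x$ with $|A\cap B_x|\ge\delta v/4$.

Put $\nu=d/2$. At a frequency of norm $t$, the characteristic function of the uniform law on the unit ball is $\Gamma(\nu+1)(2/t)^\nu J_\nu(t)$. The Bessel function $J_\nu$ is positive on $(0,\nu]$ and is bounded by one in absolute value [24]. So the characteristic function is everywhere at least $-\lambda$, where
$$\lambda=\Gamma(\nu+1)(2/\nu)^\nu\le C\sqrt d\,(2/e)^{d/2}.$$
Since $\delta\ge(4ed^2)^{-2}$, we have $\lambda\le\delta/4$ for large $d$.

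Embed the cube in the torus of side $1+\ell$. This creates no new pairs at distance less than $\ell$. On the torus, averaging over $B_x$ has eigenvalue one on constants, and all its other eigenvalues are at least $-\lambda$. By Parseval's identity,
$$\frac1v\int_A|A\cap B_x|\,dx\ge\frac{|A|^2}{2}-\lambda|A|\ge\frac\delta4|A|.$$
This proves the claim.

*Step 2.* Let $I$ be a set of $j$ indices whose points are mutually more than $\ell$ apart. Start with $A=[0,1]^d$ and repeat the following operation. Put
$$A^+=\{x\in A:|A\cap B_x|\ge\delta v/4\}.$$
If $A^+$ contains a point indexed by $I$, select the one with the smallest index and remove its ball from $A$. If not, stop.

Each selection removes volume at least $\delta v/4$. The set $I_0$ of selected indices therefore has size at most $4/(\delta v)=64e^2j/1000<j/2$.

By separation, the unselected points remain in $A$. At termination they all lie in $A\setminus A^+$. This set has volume less than $\delta$, since otherwise Step 1 would produce a point of $A^+$ inside it.

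Running the procedure on $I_0$ alone gives the same selections. So the final set $A\setminus A^+$ is a function of the points indexed by $I_0$. Condition on those points and sum over the possible sets $I_0$. This shows that a fixed $I$ is separated with probability at most $2^j\delta^{j/2}$.

Hence a separated set of size $j$ exists with probability at most
$$\binom nj2^j\delta^{j/2}\le2^{-j}.$$
The sum over $j\ge n/d^2$ tends to zero. ∎
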